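\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\def\ints{{\mathbb Z}}
\def\rats{{\mathbb Q}}
\def\proj{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\mc#1{\mathcal{#1}}
\def\ol#1{\overline{#1}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainresult}{Theorem \ref{Tmain}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Good reduction of Galois covers of curves]{Good reduction of Galois covers of curves\\ over fields of small ramification}
\author{Claude}
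\date{Autonomous unpublished manuscript}
\keywords{Galois cover, good reduction, wild ramification, tilting}

\begin{abstract}
Raynaud and Obus proved that a three-point $G$-cover defined over a $p$-adic field $K$ has potentially good reduction if $G$ has a cyclic $p$-Sylow subgroup and the absolute ramification index of $K$ is less than $(p-1)/m_G$, for a certain invariant $m_G$. We prove this criterion for covers of any curve with good reduction, with any number of equidistant branch points, which answers a question of Raynaud in a strong form. The group $G$ may be any group with abelian $p$-Sylow subgroups, any $p$-solvable group, or any simple group. If the covering curve has a point of degree prime to $p$, then $G$ may be arbitrary. We also give an application to $\ell$-adic local systems.
\end{abstract}

\maketitle

\section{Introduction}\label{Sintro}
Let $k$ be an algebraically closed field of characteristic $p$, and let $K$ be a finite extension of $K_0=\Frac(W(k))$, with valuation ring $R$ and absolute ramification index $e(K)$. By a \emph{marked curve} $(X_R,D)$ we mean a smooth proper $R$-curve $X_R$ with geometrically connected generic fiber $X$, together with a finite, possibly empty, union $D$ of disjoint sections. We consider $G$-Galois covers $f:Y\to X$ that are \'etale outside $D$. By Grothendieck (\cite{sga1}), $f$ has potentially good reduction when $p\nmid|G|$. Raynaud discovered that when $p$ divides $|G|$, good reduction can still be forced by the smallness of the field of definition. We show that this phenomenon does not depend on the curve, and depends very little on the structure of the group.

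For a finite group $G$, consider all subquotients $A/B$ of $G$ that are $\FF_p$-vector spaces, and all $g\in G$ normalizing $A$ and $B$. Let $m_G$ be the largest multiplicative order of an eigenvalue in $\ol{\FF}_p^\times$ of such a $g$ on such an $A/B$ (and $m_G=1$ if $p\nmid|G|$). If a $p$-Sylow subgroup $P$ is cyclic, then $m_G=|N_G(P)|/|Z_G(P)|$, which is the invariant used in \cite{Ob} (Lemma \ref{Lmg}).

Call $G$ \emph{exceptional} if it has a quotient $\ol G$ with a unique minimal normal subgroup $N$, such that $N$ is nonabelian and $p$ divides both $|N|$ and $|Z(\ol G/N)|$. An example is $T\wr\ints/p$, with $T$ nonabelian simple of order divisible by $p$. Simple, quasisimple and $p$-solvable groups are not exceptional.

\begin{mainresult}
Let $G$ be a finite group, and suppose that $e(K)<(p-1)/m_G$. Let $f:Y\to X$ be a $G$-cover of a marked curve, defined over $K$ as a $G$-cover. Then $f$ has potentially good reduction in each of the following cases:
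\begin{enumerate}[\rm(a)]
\item the $p$-Sylow subgroups of $G$ are abelian;
\item $G$ is not exceptional;
\item $Y$ has a closed point of degree prime to $p$.
\end{enumerate}
Good reduction is attained over a Galois extension $L/K$ whose group embeds in $Z(G)$. In case {\rm(c)}, and in case {\rm(a)} when $X=\proj^1$, the extension $L/K$ is tame, of degree dividing the exponent of $Z(G)$.
\end{mainresult}

For three-point covers of $\proj^1$, the theorem is due to Raynaud when $P$ has order $p$ (\cite[Th\'eor\`eme 0]{Ra}), and to Obus when $P$ is cyclic (\cite{Ob}). For one-point covers of elliptic curves, these two cases are due to Raynaud (\cite[Th\'eor\`eme 5.1.5]{Ra}) and Phillips (\cite{Ph}). Raynaud asked whether, for $|P|=p$, the criterion holds for covers of $\proj^1$ with $r$ equidistant branch points, provided that $r-2<p/m_G$ (\cite[Question 6.2.2]{Ra}, see also \cite[\S5]{Ob}). Case (a) answers this with no bound on $r$. It also shows that Obus's theorem, with his bound $(p-1)|Z_G(P)|/|N_G(P)|$, remains true when both ``cyclic'' and ``three-point'' are deleted (Corollary \ref{Cobus}).

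Condition (c) is necessary for good reduction over a tame extension. So, for \emph{every} finite group and every $K$ with $e(K)<(p-1)/m_G$, the theorem says exactly which covers satisfy the conclusion of Obus's theorem. We do not know whether potentially good reduction holds when (a), (b) and (c) all fail. Cases (b) and (c) use the classification of finite simple groups, through Proposition \ref{Psimple}; case (a) does not.

The bound on $e(K)$ is sharp whenever the value of $m_G$ is prescribed to be a divisor of $p-1$ (\S\ref{Ssharp}). The method also works in higher dimension, and shows that an $\ell$-adic local system of rank less than $(p-1)/e(K)$ always specializes to characteristic $p$ (Corollary \ref{Cladic}).

Ihara (\cite{Ih}, see also \cite[\S1]{Ob}) asked whether $e(K)<p-1$ suffices for good reduction when a rational point splits completely, and proved this for solvable groups. For integral points, Corollary \ref{Cihara} gives a positive answer as soon as $e(K)<(p-1)/m_T$ for all composition factors $T$ of $G$.

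\subsection{Plan of the proof}
The proofs in \cite{Ra}, \cite{Ob} and \cite{Ph} analyze the stable reduction through a vanishing cycles formula, whose strength comes from the small Euler characteristic of $X\setminus D$. We do not use the stable reduction. Instead we study the wild inertia group at the generic point of the special fiber of $X_R$, over the field $K$ itself.

Suppose this group is abelian. In \S\ref{Sval} we show that, under the bound on $e(K)$, its characters can be described by Artin--Schreier equations. If $f$ has bad reduction, the most ramified nonconstant character has a ``leading coefficient'' $u$, which is a nonconstant algebraic function on the special fiber. By properness, $u$ has a pole. In \S\ref{Stilt} we move the cover near this pole to characteristic $p$ by tilting. There, the pole is forbidden by an integrality statement proved in \S\ref{Sint}. In \S\ref{Sgoodred} we assemble these steps, and reduce Theorem \ref{Tmain} to the case of abelian wild inertia by induction on $|G|$. Examples are in \S\ref{Sexamples}, and the group theory is in Appendix \ref{Agroup}.

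Several ingredients have antecedents. The result of \S\ref{Sint} is in the spirit of Kato's integrality theorem for the refined Swan conductor (\cite{Ka}). Its proof compares two pullbacks of a torsor near the diagonal, as in the theory of Abbes and Saito (\cite{AS}, \cite{Sa}). Measuring ramification after passing to a perfect residue field is an idea of Borger (\cite{Bo}).

\subsection{Notation}\label{Snot}
The absolute Galois group of a field $E$ is $\Gamma_E$. A \emph{character} is a continuous homomorphism to $\rats_p/\ints_p$, and we identify $\ints/p^j$ with $p^{-j}\ints/\ints$. For a ring $S$, we write $S((\tau))=S[[\tau]][1/\tau]$.

A \emph{good pair} $(X_R,D)$ is a smooth proper $R$-scheme with geometrically connected fibers, together with a relative strict normal crossings divisor. Marked curves are the good pairs of relative dimension one. Put $U_R=X_R\setminus D$. Let $F$ be the completion of the function field of $X_R$ at the generic point of the special fiber, and let $M$ be the completion of the maximal unramified extension of $F$. Thus $\Gamma_M$ is the inertia subgroup of $\Gamma_F$, and it surjects onto $\Gamma_K$.

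A homomorphism $\rho:\pi_1(U_K)\to G$ to a finite group has \emph{good reduction} if it factors through $\pi_1(U_R)$. By purity of the branch locus, this is equivalent to $\rho(\Gamma_M)=1$. It has \emph{potentially good reduction} if this holds after a finite extension of $K$, and \emph{bad reduction} otherwise.

A \emph{$G$-cover} $f:Y\to X$ of a marked curve, defined over $K$, is the branched cover attached to a $\rho$ that is surjective on $\pi_1(U_{\ol K})$. Suppose $\rho$ has good reduction. By Abhyankar's lemma (\cite[XIII, 5.2, 5.3]{sga1}), the normalization $Y_R$ of $X_R$ in $Y$ is given along $D$, \'etale locally, by extracting a root of prime-to-$p$ order of an equation of $D$. So $Y_R$, with the reduced preimage of $D$, is again a marked curve, and all stabilizers in $G$ of closed points of $Y_R$ have order prime to $p$. In particular, $f$ has good reduction in the sense of \cite{Ra} and \cite{Ob}.

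\section{Characters of discrete valuation fields}\label{Sval}
In this section, $E/K_0$ is a finite extension with uniformizer $\varpi$ and
$$e:=e(E)<p-1,$$
and $M\supseteq E$ is any complete discrete valuation field with uniformizer $\varpi$ and separably closed residue field. The group $\Gamma_M$ acts trivially on the residue field of a completed algebraic closure $C$ of $M$. A character of $\Gamma_M$ is \emph{constant} if it factors through $\Gamma_E$.

\subsection{Artin--Schreier characters}
Write $\wp(y)=y^p-y$. Let $a\in p^{-1}O_M$, and let $y\in C$ satisfy $|\wp(y)-a|\le1$. Then $|y|^p\le|p|^{-1}$, so the polynomial $\wp(y+T)-\wp(y)$ has integral coefficients and reduces to $T^p-T$. By Hensel's lemma, the $p$ roots of $\wp(T)=a$ lie in $y+O_C$, and their differences from a fixed root reduce bijectively to $\FF_p$. Hence
\begin{equation}\label{Echi}
\chi_a(\sigma):=\text{the residue class of }\sigma y-y
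\end{equation}
defines a character $\chi_a:\Gamma_M\to\FF_p$ that does not depend on $y$. If $y'$ is chosen in the same way for $a'$, then $|\wp(y+y')-\wp(y)-\wp(y')|\le1$. So $\chi_{a+a'}=\chi_a+\chi_{a'}$.

If $a\in O_M$, then $\chi_a=0$. If $v_M(a)=-n$ with $1\le n\le e$, then a root of $\wp(T)=a$ has valuation $-n/p\notin\ints$. In this case $\chi_a$ cuts out a totally ramified extension of degree $p$ with ramification break $n$.

The next lemma is essentially known (cf.\ \cite{MW}, \cite{Mi}, \cite{Ku}); we include a proof.

\begin{lemma}\label{Las}
Every character $\chi$ of $\Gamma_M$ of order $p$ equals $\chi_a$ for some $a\in p^{-1}O_M$.
\end{lemma}

\begin{proof}
Let $L/M$ be the extension cut out by $\chi$, and let $\sigma\in\Gal(L/M)$ satisfy $\chi(\sigma)=1$. Let $\theta\in O_L$ be a uniformizer if the ramification index is $p$, and a lift of a generator of the residue extension otherwise. In both cases $|\sum_{i<p}a_i\theta^i|=\max|a_i\theta^i|$ for $a_i\in M$. So the minimal polynomial $h$ of $\theta$ satisfies
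$$|\sigma\theta-\theta|^{p-1}=|h'(\theta)|\ge|p\theta^{p-1}|.$$
Thus $0<v_M(\sigma\theta/\theta-1)\le e/(p-1)<1$. It follows that the ramification index is $p$, and that $n:=v_L(\sigma\theta/\theta-1)$ satisfies $n\le pe/(p-1)<e+1$. So $1\le n\le e$.

If $v_L(b)$ is prime to $p$, then $v_L(\sigma b-b)=v_L(b)+n$. The integers $-n,\dots,-1$ are prime to $p$, and $L$ and $M$ have the same residue field. So successive approximation gives $y\in L$ with $v_L(y)=-n$ and $v_L(\sigma y-y-1)\ge n$. Then
$$v_L(\sigma\wp(y)-\wp(y))\ge\min(n,\,pe-(p-1)n)=n.$$
Write $\wp(y)=a+b$ with $a\in M$ and $b\in\sum_{0<i<p}M\theta^i$. Either $b=0$ or $v_L(b)$ is prime to $p$, so the inequality gives $b\in O_L$. Hence $v_M(a)=-n$, and $\chi=\chi_a$ by (\ref{Echi}).
\end{proof}

\begin{defn}
A character $\chi$ of $\Gamma_M$ is \emph{reduced of type $(j,n,u)$} if $p^j\chi=\chi_a$, where $v_M(a)=-n$ with $1\le n\le e$, and the residue class $u$ of $\varpi^na$ does not lie in $k$.
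\end{defn}

\begin{lemma}\label{Lreduced}
Every nonconstant character $\chi$ of $\Gamma_M$ is the sum of a constant character and a reduced character.
\end{lemma}

\begin{proof}
Since $\Gamma_E$ has cohomological dimension one, the constant characters form a divisible group. Let $j$ be maximal such that $p^j\chi$ is nonconstant. After subtracting a constant character, we may assume $p^{j+1}\chi=0$. Then $p^j\chi=\chi_a$ by Lemma \ref{Las}. For $a'\in p^{-1}O_E$, the character $\chi_{a'}$ is constant, so $|a-a'|>1$. Choose $a'$ minimizing $|a-a'|$. Then the leading coefficient of $a-a'$ is not in $k$. Now subtract from $\chi$ a constant character $\chi_0$ with $p^j\chi_0=\chi_{a'}$.
\end{proof}

\subsection{Restriction to the Kummer tower}\label{Skummer}
Let $\Omega\supseteq k$ be an algebraically closed field, and put $E_\Omega=E\otimes_{W(k)}W(\Omega)$. Fix compatible $p$-power roots of $\varpi$. The completion of $E_\Omega(\varpi^{1/p^\infty})$ is a perfectoid field. Its tilt is the completed perfection of the field of norms $\Omega((\tau))$, where $\tau=(\varpi,\varpi^{1/p},\dots)$ (\cite[\S4]{Wi}, \cite[\S3]{Sc}). This gives an embedding
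\begin{equation}\label{Etilt}
\Gamma_{\Omega((\tau))}\cong\Gamma_{E_\Omega(\varpi^{1/p^\infty})}\subseteq\Gamma_{E_\Omega},
\end{equation}
which is functorial in $\Omega$, and is defined for any value of $e(E)$. Write $\chi^\flat$ for the restriction of $\chi$ along (\ref{Etilt}). A character of $\Gamma_{\Omega((\tau))}$ is \emph{constant} if it factors through $\Gamma_{k((\tau))}$. If $\chi$ is constant, then so is $\chi^\flat$.

\begin{defn}\label{Dsimple}
A character of $\Gamma_{\Omega((\tau))}$ is \emph{simple} if it corresponds, under Artin--Schreier--Witt theory, to a Witt vector $(a_0,\dots,a_j)$ of polynomials in $\tau^{-1}$ such that $\nu:=\deg a_0$ is positive and prime to $p$, and $\deg a_i<p^i\nu$ for $i\ge1$. Its \emph{level} is $p^j\nu$, and its \emph{leading coefficient} is the coefficient of $\tau^{-\nu}$ in $a_0$.
\end{defn}

\begin{prop}\label{Pflat}
If a character $\chi$ of $\Gamma_{E_\Omega}$ is reduced of type $(j,n,u)$, then $\chi^\flat$ is simple, with level $p^jn$ and leading coefficient $u$.
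\end{prop}

\begin{proof}
Represent $\chi^\flat$ by a Witt vector $(a_0,\dots,a_j)$ in standard form, meaning that each $a_i$ is an $\Omega$-linear combination of the $\tau^{-l}$ with $l>0$ and $p\nmid l$.

We first find $a_0$. Write $p^j\chi=\chi_a$. The map $x\mapsto x^\sharp$ induces a ring isomorphism $O_{C^\flat}/\tau^e\cong O_C/p$. Under it, $\varpi^na$ corresponds to some $b\in\Omega[\tau]$ with $b(0)=u$. Let $y_1\in C^\flat$ satisfy $\wp(y_1)=b\tau^{-n}$. Put $\xi=\tau^{n/p}y_1\in O_{C^\flat}$ and $y=\varpi^{-n/p}\xi^\sharp$. The equation $\xi^p-\tau^{n(p-1)/p}\xi=b$ gives $\varpi^n\wp(y)\equiv\varpi^na\pmod p$. Since $n\le e$, we get $|\wp(y)-a|\le1$. If $\sigma\in\Gamma_{\Omega((\tau))}$ and $\sigma y_1=y_1+i$, then $\sigma\xi^\sharp\equiv\xi^\sharp+i\varpi^{n/p}\pmod p$, so $\chi_a(\sigma)=i$ by (\ref{Echi}). Since $n<p$, this shows that $a_0$ is the polar part of $b\tau^{-n}$. It has degree $n$ and leading coefficient $u$.

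Next we bound the ramification. The character $p^j\chi$ has break $n$. Since $e/(p-1)<1$, raising to the power $p^j$ is an isomorphism $U^{n+1}\to U^{n+1+je}$ of higher unit groups of $E_\Omega$. By local class field theory for algebraically closed residue fields (\cite{Se}; see also \cite{Ma}), the largest upper break of $\chi$ is at most $n+je$.

The Herbrand function of $E_\Omega(\varpi^{1/p^{i+1}})/E_\Omega(\varpi^{1/p^i})$ is $x\mapsto\max(x,\,p(x-p^ie))$. As $e/(p-1)<n\le e$, it sends $p^i(n+(j-i)e)$ to $p^{i+1}(n+(j-i-1)e)$ if $i<j$, and it fixes $p^jn$ if $i\ge j$. So the Herbrand function $\Psi$ of the whole tower satisfies $\Psi(n+je)=p^jn$. By \cite[Corollaire 3.3.6]{Wi}, the upper ramification groups satisfy
$$\Gamma_{\Omega((\tau))}^{\Psi(x)}=\Gamma_{\Omega((\tau))}\cap\Gamma_{E_\Omega}^x.$$
Thus the largest upper break of $\chi^\flat$ is at most $p^jn$. For a Witt vector in standard form, this break is $\max_ip^{j-i}\deg a_i$ (\cite[Theorem 1.1]{Ga}). So $\deg a_i\le p^in$. For $i\ge1$ the inequality is strict, because $a_i$ has no term of degree divisible by $p$.
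\end{proof}

\section{Integrality of the leading coefficient}\label{Sint}
In this section, $\Omega\supseteq k$ is an algebraically closed field with a nonarchimedean absolute value that is trivial on $k$, and $S\subseteq\Omega$ is its valuation ring. The point of the following result is that the finite group $G$ is arbitrary, so that the characters $\lambda_i\circ\rho$ need not extend over $S((\tau))$.

\begin{prop}\label{Pint}
Let $\mc Y$ be a $G$-torsor over $S((\tau))$ whose restriction to $\Omega((\tau))$ is given by $\rho:\Gamma_{\Omega((\tau))}\to P\subseteq G$, where $P$ is an abelian $p$-group. Suppose that $\Hom(P,\rats_p/\ints_p)$ has generators $\lambda_1,\dots,\lambda_s$ such that each $\lambda_i\circ\rho$ is the sum of a constant character and a character $\chi_i$ that is zero or simple. If $\chi_1$ is simple, and no $\chi_i$ has larger level, then the leading coefficient $u$ of $\chi_1$ lies in $S$.
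\end{prop}

\begin{proof}
Let $r$ be the level of $\chi_1$.

\emph{Step 1: two nearby embeddings.} Choose a finite separable extension $k((\theta))$ of $k((\tau))$ that kills the constant characters in the statement, and write $\tau=g(\theta)$. Expand
$$g(\theta(1+Z))/g(\theta)=1+\sum_{l\ge1}c_lZ^l,\qquad c_l\in k[[\theta]].$$
Modulo $\theta$ this series is a positive power of $1+Z$, so some $c_l$ is a unit. Hence $\alpha\mapsto\min_l(v_\theta(c_l)+l\alpha)$ increases continuously from $0$ to $\infty$ for $\alpha\ge0$. It takes the value $r\,v_\theta(\tau)$ at a rational number $\alpha=b/N$, with $b$ and $N$ positive integers. Define continuous $S$-algebra maps
$$i_0,i_1:S((\theta))\to S[z]((w)),\qquad i_0(\theta)=w^N,\quad i_1(\theta)=w^N(1+zw^b),$$
and likewise with $\Omega$ in place of $S$. They agree modulo $z$. Identify $\tau$ with $i_0(\tau)$, and let $v$ be the $w$-adic valuation, normalized by $v(\tau)=1$. By the choice of $\alpha$,
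\begin{equation}\label{Emove}
i_1(\tau)=\tau(1+\tau^rh),\qquad h\in k[z][[w]],\quad h\equiv A(z)\pmod w,
\end{equation}
where $A\in k[z]$ is nonzero and $A(0)=0$.

\emph{Step 2: the effect on a simple character.} Let $\mathbf a=(a_0,\dots,a_j)$ be as in Definition \ref{Dsimple}, with level $p^j\nu\le r$ and leading coefficient $u'$. We claim that the Witt vector $\Delta\mathbf a:=i_1(\mathbf a)-i_0(\mathbf a)$ has entries in $\Omega[z][[w]]$, and that if $p^j\nu=r$, then
\begin{equation}\label{Ediff}
\Delta\mathbf a\equiv(0,\dots,0,-\nu(u')^{p^j}A(z))\pmod w.
\end{equation}
Put $x_i=i_0(a_i)$ and $d_i=i_1(a_i)-x_i$. By (\ref{Emove}), we have $v(x_i)\ge-p^i\nu$ and $v(d_i)\ge r-p^i\nu$, and both inequalities are strict for $i\ge1$. The leading terms of $x_0$ and $d_0$ are $u'\tau^{-\nu}$ and $-\nu u'\tau^{r-\nu}A(z)$.

The $l$th entry of $\Delta\mathbf a$ is a universal integral polynomial in the $x_i$ and $d_i$. It is homogeneous of weight $p^l$ when $x_i$ and $d_i$ have weight $p^i$, and it vanishes when all $d_i$ do. A monomial of degree $c\ge1$ in the $d_i$ therefore has valuation at least $cr-p^l\nu\ge0$. Its valuation can be zero only if $l=j$, $p^j\nu=r$, and the monomial is $x_0^{p^j-1}d_0$. This monomial has coefficient $1$, as one sees by setting $x_i=d_i=0$ for $i\ge1$ and comparing ghost components modulo $d_0^2$. The claim follows.

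\emph{Step 3: an isomorphism with bounded coefficients.} The scheme $\mc I=\Isom_G(i_0^*\mc Y,i_1^*\mc Y)$ is finite \'etale over $S[z]((w))$, and has the identity as a section modulo $z$. Let $\mc Z$ be the $P$-torsor given by $\rho$. Over $\Omega[z]((w))$, the $P$-torsor $\mc J=\Isom_P(i_0^*\mc Z,i_1^*\mc Z)$ is an open and closed subscheme of $\mc I$, and it contains the identity modulo $z$. The image of the class of $\mc J$ under $\lambda_i$ is the Artin--Schreier--Witt class of $\Delta\mathbf a^{(i)}$, where $\mathbf a^{(i)}$ is the Witt vector of $\chi_i$.

By Step 2, each $\Delta\mathbf a^{(i)}$ has entries in the strictly henselian ring $\Omega[[z,w]]$. Since the $\lambda_i$ generate the dual of $P$, the torsor $\mc J$ is trivial over $\Omega[[z]]((w))$. So it has a section $\phi$ over this ring that is the identity modulo $z$. On the other hand, the identity lifts to a section of $\mc I$ over the $z$-adically complete ring $S((w))[[z]]$. These two sections agree over $\Omega((w))[[z]]$, by uniqueness of lifts. So $\phi$, as a section of $\mc I$, is defined over
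$$\Omega[[z]]((w))\cap S((w))[[z]]=S[[z]]((w)).$$
Let $\Lambda\subseteq\Omega[[z]]$ be the ring of series with bounded coefficients. Then $\Lambda((w))$ contains both $S[[z]]((w))$ and $\Omega[z]((w))$. Thus $\phi$ trivializes $\mc J$ over $\Lambda((w))$.

\emph{Step 4: conclusion.} Applying $\lambda_1$, we obtain $\mathbf y\in W_{j+1}(\Lambda((w)))$ with $\mathrm{Frob}(\mathbf y)-\mathbf y=\Delta\mathbf a^{(1)}$. Since $\Lambda$ is a domain, induction on the index shows that the entries of $\mathbf y$ lie in $\Lambda[[w]]$. Reduce modulo $w$ and use (\ref{Ediff}). The first $j$ entries of $\mathbf y$ then lie in $\FF_p$, and after subtracting an element of $W_{j+1}(\FF_p)$ we may assume that they vanish. The last entry is a bounded series $y=\sum y_lz^l$ with
$$y^p-y=cA(z),\qquad c=-\nu u^{p^j}.$$
Let $d\ge1$ be the order of vanishing of $A$ at $0$. Comparing coefficients gives $y_l=0$ for $0<l<d$, and $|y_d|=|c|$. If $|c|>1$, then induction gives $|y_{p^id}|=|c|^{p^i}$ for all $i$, so $y$ is unbounded. Hence $|c|\le1$, and $u\in S$ because $p\nmid\nu$.
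\end{proof}

\section{The tilted cover}\label{Stilt}
Let $(X_R,D)$ be a good pair, let $M$ be as in \S\ref{Snot}, and let $\Omega$ be an algebraic closure of the residue field of $M$. The next proposition is where we use the properness of $X_R$ and the shape of $D$.

\begin{prop}\label{Ptilt}
Let $\rho:\pi_1(U_K)\to G$ be a homomorphism to a finite group. Let $S\subseteq\Omega$ be as in \S\ref{Sint}, and let $E/K$ be a finite extension with uniformizer $\varpi$. Then there is a continuous $K$-embedding $\iota:M\to K_\Omega$, inducing the inclusion on residue fields, such that the composite
$$\Gamma_{\Omega((\tau))}\subseteq\Gamma_{E_\Omega}\subseteq\Gamma_{K_\Omega}\xrightarrow{\ \iota^*\ }\Gamma_M\xrightarrow{\ \rho\ }G$$
comes from a $G$-torsor over $S((\tau))$.
\end{prop}

\begin{proof}
By properness, $\Spec\Omega\to X_k$ extends to $\Spec S\to X_k$. Choose an affine neighborhood $\Spec B\subseteq X_R$ of the image of the closed point, with an \'etale map $R[t_1,\dots,t_d]\to B$ such that $D$ is given by $t_1\cdots t_c=0$. Let $\ol t_i\in S$ be the image of $t_i$; it is nonzero. The ring $S$ is perfect, so $R_S:=R\otimes_{W(k)}W(S)$ is $p$-adically complete, and $R_S\otimes_Rk=S$. By \'etaleness, $B\to S$ lifts uniquely to an $R$-algebra map $B\to R_S$ sending each $t_i$ to the Teichm\"uller lift $[\ol t_i]$. The composite $B\to R_S\subseteq O_{K_\Omega}$ extends to the local ring at the generic point of $X_k$, then to its strict henselization, and then to the completion. This defines $\iota$.

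Let $n=|G|$ and $B'=B[t_1^{1/n},\dots,t_c^{1/n}]$. The ring $B'[1/p]$ is smooth over $K$. By Abhyankar's lemma in characteristic zero and purity, the pullback of the torsor defined by $\rho$ extends to a $G$-torsor over $B'[1/p]$. Each $\ol t_i$ has an $n$th root in $S$, so $B\to R_S$ extends to $B'$. We obtain a $G$-torsor over $R_S[1/p]$ whose restriction to $K_\Omega$ is given by $\rho\circ\iota^*$.

Pull this torsor back to
$$\mc B=\bigl(W(S)\,\widehat\otimes_{W(k)}\,O_E[\varpi^{1/p^\infty}]\bigr)[1/p].$$
The ring in parentheses is flat over $O_E[\varpi^{1/p^\infty}]$, and its reduction modulo $p$ is $S[\tau^{1/p^\infty}]/(\tau^{e(E)})$. So $\mc B$ is perfectoid, and its tilt $\mc B^\flat$ is the completed perfection of $S((\tau))$. The categories of finite \'etale algebras over $\mc B$ and $\mc B^\flat$ are equivalent (\cite[Theorems 5.25 and 7.9]{Sc}, \cite[Theorem 3.6.21]{KL}). The same holds for $\mc B^\flat$ and $S((\tau))$. Indeed, passing to the perfection does not change this category. Neither does completing, because the perfection of $S[[\tau]]$ is henselian along $\tau$ (\cite[Proposition 5.4.53]{GR}). These equivalences are compatible with the inclusion $S\subseteq\Omega$, and for $\Omega$ they define (\ref{Etilt}). This yields the required torsor.
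\end{proof}

\section{Good reduction}\label{Sgoodred}
Let $\pi$ be a uniformizer of $K$. The tame extensions of $M$ are the fields $M_d=M(\pi^{1/d})$ with $p\nmid d$. So every finite quotient of $\Gamma_M$ has the form $P\rtimes\langle g\rangle$, with $P$ a $p$-group and $g$ of order prime to $p$. The following criterion is the core of the paper.

\begin{prop}\label{Pmain}
Let $(X_R,D)$ be a good pair of any dimension, and let $\rho:\pi_1(U_K)\to G$ be a homomorphism to a finite group. Write $\rho(\Gamma_M)=P\rtimes\langle g\rangle$. If $P$ is abelian, and every eigenvalue of $g$ on $P/pP$ has order less than $(p-1)/e(K)$, then $\rho$ has potentially good reduction.
\end{prop}

\begin{proof}
Let $m$ be the order of $g$. The cyclotomic polynomials $\Phi_d$ with $d\mid m$ are pairwise coprime modulo $p$. So $P=\bigoplus_{d\mid m}P_d$, where $\Phi_d(g)$ kills $P_d$. If $P_d\ne0$, then $g$ has an eigenvalue of order $d$, so the field $E_d=K(\pi^{1/d})$ has $e(E_d)<p-1$.

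Choose generators $\lambda_1,\dots,\lambda_s$ of the dual of $P$ such that $\lambda_i$ factors through a nonzero $P_{d_i}$. Since $g^{d_i}$ acts trivially on $P_{d_i}$, the character $\lambda_i$ extends to $P\rtimes\langle g^{d_i}\rangle=\rho(\Gamma_{M_{d_i}})$. So $\lambda_i\circ\rho$ is a character of $\Gamma_{M_{d_i}}$, and \S\ref{Sval} applies to $M_{d_i}/E_{d_i}$. If all these characters are constant, then some finite extension of $E_m$ kills them, and $\rho$ has good reduction over that extension.

Suppose not. By Lemma \ref{Lreduced}, each nonconstant $\lambda_i\circ\rho$ is the sum of a constant character and a reduced character, of type $(j_i,n_i,u_i)$ say. Put $r_i=p^{j_i}n_im/d_i$, and renumber so that $r_1$ is the largest of these numbers. Since $u_1\notin k$, it is transcendental over $k$. So $\Omega$ has an absolute value, trivial on $k$, with $|u_1|>1$. Let $S$ be its valuation ring.

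Apply Proposition \ref{Ptilt} with $E=E_m$ and $\varpi=\pi^{1/m}$. The resulting homomorphism $\Gamma_{\Omega((\tau))}\to G$ takes values in $\rho(\Gamma_{M_m})=P$. Pullback along $\iota:M_{d_i}\to(E_{d_i})_\Omega$ preserves constant characters, and also reduced characters together with their types. Apply Proposition \ref{Pflat} to $E_{d_i}$ with the uniformizer $\varpi^{m/d_i}$. It turns the $i$th reduced character into a simple character of $\Gamma_{\Omega((\tau^{m/d_i}))}$. As $p\nmid m$, the restriction of this character to $\Gamma_{\Omega((\tau))}$ is simple, with level $r_i$ and leading coefficient $u_i$. Proposition \ref{Pint} now gives $u_1\in S$, a contradiction.
\end{proof}

For the induction we need to know the field over which good reduction is attained (cf.\ \cite[Proposition 4.1.2]{Ra}).

\begin{lemma}\label{Ltwist}
Let $f:Y\to X$ be a $G$-cover of a marked curve, given by $\rho:\pi_1(U_K)\to G$, with potentially good reduction.
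\begin{enumerate}[\rm(i)]
\item There is a homomorphism $\psi:\Gamma_K\to Z(G)$ that agrees with $\rho$ on $\Gamma_M$. Thus $\rho\psi^{-1}$ has good reduction, and the fixed field $L$ of $\ker\psi$ is the smallest extension over which $f$ has good reduction.
\item The extension $L/K$ is tame if and only if $Y$ has a closed point of degree prime to $p$.
\item If $f$ splits completely over a point of $U_R(R)$, then $L=K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $K'/K$ be a finite Galois extension over which $f$ has good reduction. The special fiber of the smooth model of $Y_{K'}$ is connected, hence irreducible, so $\rho(\Gamma_{FK'})=G$. The normal subgroups $\Gamma_{FK'}$ and $\Gamma_M$ of $\Gamma_F$ intersect in $\Gamma_{MK'}$, which $\rho$ kills. So their images commute. Thus $\rho|_{\Gamma_M}$ has central image, and it factors through $\Gamma_M/\Gamma_{MK'}=\Gal(K'/K)$.

(ii) Let $Y_1$ be the cover given by $\rho\psi^{-1}$, so that $Y$ is the twist of $Y_1$ by $\psi$. A point of $Y(K'')$ gives a point $y\in Y_1(\ol K)$ with $\sigma y=\psi(\sigma)^{\pm1}y$ for all $\sigma\in\Gamma_{K''}$. As $k$ is algebraically closed, $y$ and $\sigma y$ have the same specialization on the smooth model of $Y_1$. So $\psi(\Gamma_{K''})$ fixes a closed point of this model, and has order prime to $p$. If $p\nmid[K'':K]$, then $\psi(\Gamma_K)$ also has order prime to $p$. Conversely, $Y(L)\neq\emptyset$ by Hensel's lemma.

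(iii) The section $\Gamma_K\to\pi_1(U_K)$ given by the point is killed by $\rho$. It is also killed by $\rho\psi^{-1}$, because $\pi_1(\Spec R)=1$. So $\psi$ is trivial.
\end{proof}

\begin{theorem}\label{Tmain}
Let $G$ be a finite group, and suppose that $e(K)<(p-1)/m_G$. Let $f:Y\to X$ be a $G$-cover of a marked curve, defined over $K$ as a $G$-cover. Then $f$ has potentially good reduction in each of the following cases:
\begin{enumerate}[\rm(a)]
\item the $p$-Sylow subgroups of $G$ are abelian;
\item $G$ is not exceptional;
\item $Y$ has a closed point of degree prime to $p$.
\end{enumerate}
Good reduction is attained over a Galois extension $L/K$ whose group embeds in $Z(G)$. In case {\rm(c)}, and in case {\rm(a)} when $X=\proj^1$, the extension $L/K$ is tame, of degree dividing the exponent of $Z(G)$.
\end{theorem}

\begin{proof}
Write $\rho(\Gamma_M)=P\rtimes\langle g\rangle$. If $P$ is abelian, then the eigenvalues of $g$ on $P/pP$ have order at most $m_G$, and Proposition \ref{Pmain} applies. This settles case (a).

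For (b) and (c) we induct on $|G|$, the trivial group being clear. The hypotheses pass to quotient covers, so $Y/N\to X$ has potentially good reduction for every minimal normal subgroup $N$. If there are two such subgroups $N_1\neq N_2$, we are done, because $G$ embeds in $G/N_1\times G/N_2$. So assume that $N$ is unique. Let $\ol\rho$ be $\rho$ modulo $N$, and let $\ol\psi:\Gamma_K\to Z(G/N)$ be attached to it by Lemma \ref{Ltwist}. Then $PN/N\subseteq\ol\psi(\Gamma_K)$ is central in $G/N$. There are four possibilities.

If $p\nmid|N|$, then $P$ embeds in $Z(G/N)$, so $P$ is abelian.

Suppose $N$ is nonabelian of order divisible by $p$. Then $\ol\psi(\Gamma_K)$ has order prime to $p$. In case (b) this holds by the definition of exceptional groups, and in case (c) it holds by Lemma \ref{Ltwist}(ii). So $P\subseteq N$. Now $N$ is a power of a simple group $T$ with $m_T\le m_G<p-1$, so $P$ is abelian by Proposition \ref{Psimple}.

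Suppose $N$ is an abelian $p$-group that is not central. Then $H=PN$ is a normal $p$-subgroup of $G$. The group $N\cap Z(H)$ is nontrivial and normal in $G$, so $N\subseteq Z(H)$. The commutator thus induces a $G$-equivariant map $H/N\times H/N\to N$. Since $G$ acts trivially on $H/N$, its values lie in $N\cap Z(G)=1$. So $P$ is abelian again.

Finally, suppose $N$ is a central $p$-group. Let $(X'_R,D')$ be the marked curve given by the $G/N$-cover $\ol\rho\,\ol\psi^{-1}$, which has good reduction. On $\pi_1(U'_K)$ we have $\ol\rho=\ol\psi$. Restricting $\rho$ to a $K$-point of $U'_K$ gives a lift $\tilde\psi:\Gamma_K\to G$ of $\ol\psi$. Since $N$ is central, $\rho\tilde\psi^{-1}:\pi_1(U'_K)\to N$ is a homomorphism. It has potentially good reduction by Proposition \ref{Pmain}, as $e(K)<p-1$. Hence so does the restriction of $\rho$ to $\pi_1(U'_K)$. Since $U'_R\to U_R$ is \'etale, the two curves have the same field $M$, and so $\rho$ has potentially good reduction.

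It remains to discuss $L$. Lemma \ref{Ltwist} shows that $\Gal(L/K)$ embeds in $Z(G)$, and that $L/K$ is tame in case (c). In case (a), suppose $p$ divides $|Z(G)|$. The transfer to a $p$-Sylow subgroup is injective on the $p$-part of $Z(G)$, so $G$ has a quotient $\ints/p$. The corresponding cover has potentially good reduction, so its branching indices are prime to $p$, and it is \'etale. This is impossible if $X=\proj^1$, so $L/K$ is tame in that case too. A tame extension of $K$ is cyclic, so its degree divides the exponent of $Z(G)$.
\end{proof}

\begin{corollary}\label{Cobus}
Let $G$ be any finite group, with $p$-Sylow subgroup $P$, and suppose $e(K)\,|N_G(P)/Z_G(P)|<p-1$. Let $f$ be a $G$-cover of $\proj^1$ defined over $K$, branched at any number of $K$-points with distinct specializations. Then $f$ has good reduction over a tame extension of degree dividing the exponent of $Z(G)$.
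\end{corollary}

\begin{proof}
The $p$-group $P/Z(P)$ embeds in $N_G(P)/Z_G(P)$, which has order less than $p$. So $P$ is abelian. Now apply Lemma \ref{Lmg} and Theorem \ref{Tmain}(a).
\end{proof}

\begin{corollary}\label{Cihara}
Let $f$ be a $G$-cover of a marked curve, defined over $K$, that splits completely over a point of $U_R(R)$. If $e(K)<(p-1)/m_T$ for every composition factor $T$ of $G$, then $f$ has good reduction over $K$.
\end{corollary}

\begin{proof}
Let $N$ be a maximal normal subgroup of $G$. The simple group $G/N$ is not exceptional, so $Y/N\to X$ has good reduction by Theorem \ref{Tmain}(b) and Lemma \ref{Ltwist}(iii). Its smooth model is a marked curve. The given point lifts to an $R$-point of this model outside the marked sections, and $Y\to Y/N$ splits completely over the lift. We conclude by induction on $|G|$.
\end{proof}

\begin{remark}
When (a), (b) and (c) all fail, only the second of the four possibilities in the proof of Theorem \ref{Tmain} is affected. There, the wild inertia of $K$ may act on $N$ by outer automorphisms, so that $P$ need not be abelian.
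\end{remark}

\section{Examples}\label{Sexamples}

\subsection{Linear groups}
Let $\Lambda$ be a finite local ring of residue characteristic $\ell\ne p$, let $n<p$, and let $G=GL_n(\Lambda)$. A $p$-Sylow subgroup $P$ embeds in $GL_n(\ol\FF_\ell)$. The irreducible constituents of this representation have $p$-power degree, hence degree one. So $P$ is abelian, and its dual is generated by a set of at most $n$ characters that $N_G(P)$ permutes. The eigenvalues of a permutation matrix of size at most $n$ have order at most $n$, so Lemma \ref{Lmg} gives $m_G\le n$.

Thus Theorem \ref{Tmain}(a) applies to every subquotient of $GL_n(\Lambda)$ as soon as $n\,e(K)<p-1$. For instance, if $p>n+1$ and $p\nmid q$, then every $PGL_n(q)$-cover of a marked curve that is defined over $K_0$ has good reduction. When $q\equiv1\pmod p$, the $p$-Sylow subgroups here have rank $n-1$.

\begin{corollary}\label{Cladic}
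Let $(X_R,D)$ be a good pair of any dimension, let $\ell\neq p$, and suppose $n\,e(K)<p-1$. Then every continuous representation $\pi_1(U_K)\to GL_n(\ol\rats_\ell)$ is trivial on the kernel of $\pi_1(U_{\ol K})\to\pi_1(U_{\ol R})$, where $\ol R$ is the valuation ring of $\ol K$.
\end{corollary}

\begin{proof}
After conjugation, the image lies in $GL_n(O)$, with $O$ the ring of integers of a finite extension of $\rats_\ell$. Apply Proposition \ref{Pmain} to the reduction modulo each power of $\ell$.
\end{proof}

\subsection{Sharpness}\label{Ssharp}
For each $m\mid p-1$, there is a three-point cover with bad reduction and group $G=\ints/p\rtimes\ints/m$ (with faithful action, so that $m_G=m$) that is defined over a field with $e(K)=(p-1)/m$. For $m=1$, take $y^p=x(1-x)$ over $K_0(\zeta_p)$. For $m=2$, take the dihedral cover with branching indices $(2,2,p)$ over $K_0(\zeta_p+\zeta_p^{-1})$. For $m\ge3$ one can even have prime-to-$p$ branching, using metacyclic covers of the kind studied in \cite{We}. We recall the argument.

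Let $J$ be the Jacobian, over $W(k)$, of the curve $Z: z^m=x(1-x)$. For each faithful character $\ints/m\to\ints_p^\times$, the corresponding summand of $J[p^\infty]$ has height one, and inverse characters give dual summands. So one of them is $\mu_{p^\infty}$. The corresponding quotient $\mu_p(\ol K_0)$ of $J[p](\ol K_0)=\pi_1(Z_{\ol K_0})^{\rm ab}/p$ defines an \'etale cover $Y\to Z_{\ol K_0}$, and $Y\to\proj^1$ is a $G$-cover. It has bad reduction, because $\mu_{p^\infty}$ has no nontrivial \'etale quotient. The group $\Gamma_{K_0}$ preserves the kernel of $\pi_1(U_{\ol K_0})\to G$, and maps to $\Out(G)=\FF_p^\times/\mu_m$ through the cyclotomic character. Since $Z(G)=1$, the $G$-cover is defined over the subfield $K\subseteq K_0(\zeta_p)$ of degree $(p-1)/m$.

As $G$ embeds in $GL_m(\ol\rats_\ell)$, these covers also show that Corollary \ref{Cladic} is sharp when $n\mid p-1$.

\begin{remark}
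In the last example, the inertia groups above $0$ are self-normalizing, so the points of $Y$ above $0$ are $K$-rational. Nearby $K$-points of $Y$ give completely split fibers. Taking $m=p-1$ shows that in Corollary \ref{Cihara} one cannot replace $U_R(R)$ by $U_K(K)$.
\end{remark}

\begin{remark}
For nontrivial cyclic $P$, the number $(p-1)/m_G$ counts the conjugacy classes of elements of order $p$, and the criterion is stated that way in the introduction of \cite{Ob}. That form does not extend to abelian $P$. The Fermat cover with group $(\ints/p)^2$ has bad reduction and is defined over $K_0(\zeta_p)$, while its group has $p^2-1$ such classes.
\end{remark}

\appendix

\section{The invariant $m_G$}\label{Agroup}
It is clear from the definition that $m_H\le m_G$ for every subquotient $H$ of $G$.

\begin{lemma}\label{Lmg}
Suppose $G$ has a nontrivial abelian $p$-Sylow subgroup $P$. Then $m_G$ is the largest order of an eigenvalue of an element of $N_G(P)$ on $P/pP$. In particular $m_G\le|N_G(P)/Z_G(P)|$, with equality if $P$ is cyclic.
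\end{lemma}

\begin{proof}
Let $g$ and $A/B$ be as in the definition of $m_G$. After conjugating, we may assume that a $p$-Sylow subgroup $Q$ of $A$ lies in $P$. It surjects onto $A/B$. Multiplying $g$ by an element of $A$ does not change its action on $A/B$, so by the Frattini argument we may assume that $g$ normalizes $Q$. Then $P$ and $gPg^{-1}$ are $p$-Sylow subgroups of $Z_G(Q)$, so $g$ acts on $Q$ in the same way as some $n\in N_G(P)$. Thus $A/B$ is a subquotient of the $\langle n\rangle$-module $P$. Each $p^iP/p^{i+1}P$ is a quotient of $P/pP$, which gives the first assertion. If $P$ is cyclic, then the prime-to-$p$ group $N_G(P)/Z_G(P)$ acts faithfully on $P/pP\cong\FF_p$, which gives the equality.
\end{proof}

\begin{prop}\label{Psimple}
If $T$ is a nonabelian finite simple group with $m_T<p-1$, then the $p$-Sylow subgroups of $T$ are abelian.
\end{prop}

\begin{proof}
The hypothesis forces $p$ to be odd. If $p=3$, then $m_T=1$. So an element of order prime to $p$ that normalizes a $p$-subgroup acts trivially on its Frattini quotient, and hence centralizes it. By Frobenius's theorem, $T$ has a normal $p$-complement, so $p\nmid|T|$.

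Let $p\ge5$, and suppose the $p$-Sylow subgroups are nonabelian. Call an element of order $p$ \emph{rational} if it is conjugate to all its nontrivial powers. It suffices to find a subquotient of $T$ with a rational element of order $p$, since then $m_T\ge p-1$. The group $S_p$ has such an element. We go through the classification.

If $T=A_n$, then $n\ge p^2$, so $T$ contains $S_p$.

Let $T$ be of Lie type in characteristic $p$. It is not of type $A_1$, so it has a subquotient $PSL_3(q)$, $PSU_3(q)$ or $PSp_4(q)$, with $q$ a power of $p$. In the first two groups, conjugation by diagonal matrices shows that transvections are rational. The third has the subquotient $PGL_2(q)$, in which nontrivial unipotent elements are rational.

Let $T$ be of Lie type in characteristic different from $p$. A $p$-Sylow subgroup normalizes a maximal torus of the ambient algebraic group (\cite[II, 5.19]{SS}; see also \cite[Theorem 4.10.2]{GLS}). Since it is nonabelian, $p$ divides the order of the absolute Weyl group $W$. So the type is $A_{n-1}$, $B_n$, $C_n$ or $D_n$ with $n\ge p$, or $E_6$ with $p=5$, or $E_7$ or $E_8$ with $p\le7$. In each case $W$ contains $S_p$. If $T$ is untwisted, then $W$ is a subquotient of $T$. The monomial matrices show that $S_n$ is a subquotient of $PSU_n(q)$, and $PSU_6(q)$ is a subquotient of ${}^2E_6(q)$. Finally, a Levi subgroup of ${}^2D_n(q)$ has the quotient $PGL_{n-1}(q)$. This group contains $S_p$, through its representation of degree $p-1$.

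The Tits group has abelian $p$-Sylow subgroups for $p\ge5$. If $T$ is sporadic and $p^3$ divides $|T|$, then one of the following holds:
\begin{itemize}
\item $p=5$ and $T$ is $HS$, $McL$, $Co_1$, $Co_2$, $Co_3$, $Ru$, $HN$, $Ly$, $Th$, $\mathbb B$ or $\mathbb M$;
\item $p=7$ and $T$ is $He$, $O'N$, $Fi_{24}'$ or $\mathbb M$;
\item $(p,T)$ is $(11,J_4)$ or $(13,\mathbb M)$.
\end{itemize}
In each case the character table in \cite{Atlas} shows a rational class of order $p$.
\end{proof}

\end{document}
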